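\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{Def}{Definition}

\newcounter{pg}[section]
\newcommand{\pg}{\medskip\stepcounter{pg}\noindent{\bf\arabic{pg}.}\ }

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A smooth global connecting lemma]{A smooth global connecting lemma\\ for volume-preserving systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global connecting lemma for volume-preserving diffeomorphisms and flows, in every dimension $d\ge2$ and in every $C^r$ topology, $1\le r\le\infty$. If finitely many connected open sets are pairwise joined by orbits, then an arbitrarily small volume-preserving perturbation has a single orbit which visits all of them. No other hypothesis is made on the dynamics.

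By KAM theory, a generic smooth volume-preserving system need not be transitive. We use the lemma to describe how transitivity fails. The only obstruction is a separating invariant set which single orbits fill up to any precision. Some Hausdorff limit of orbit segments cuts the manifold into pieces of at most half the total volume. The quotient of the manifold by the continuous first integrals is a dendrite.
\end{abstract}

\maketitle

\section{Introduction and main result}

Throughout the paper, $M$ is a closed connected $C^\infty$ manifold of dimension $d\ge2$, and $\mu$ is a probability measure on $M$ with a smooth positive density. For $r\in\{1,2,\dots,\infty\}$, we write $\Diff^r_\mu(M)$ for the group of $C^r$ diffeomorphisms which preserve $\mu$, endowed with the $C^r$ topology.

\pg The quasi-ergodic hypothesis predicts that a typical conservative system has an orbit which visits every open set. In low regularity this is a theorem. It is due to Oxtoby and Ulam \cite{OU} for homeomorphisms, to Bonatti and Crovisier \cite{BC} in $\Diff^1_\mu(M)$, and to Bessa \cite{Be} for incompressible $C^1$ flows in dimension at least three. Tang and Li \cite{TL} recently obtained generic ergodicity in $\Diff^1_\mu(M)$.

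The results of \cite{BC,Be} belong to a family of perturbation lemmas which grew out of Hayashi's connecting lemma \cite{Ha}. The one closest to our subject is Crovisier's \emph{global connecting lemma} \cite{Cr}, which produces one orbit passing near several prescribed points. These lemmas are proved with perturbations supported in very small boxes. They rely on the invariance of the $C^1$ norm under rescaling, which is lost for $r\ge2$.

\pg In high regularity the hypothesis is false. There are open subsets of $\Diff^\infty_\mu(M)$ whose elements have Cantor families of invariant tori of codimension one, by the work of Cheng--Sun, Herman and Xia \cite{CS,Yo,Xi}. The natural problem is therefore the following.

\medskip
\noindent{\bf The smooth global connecting problem.} \emph{Which finite families of connected open sets are visited by a single orbit of a $C^r$-generic volume-preserving diffeomorphism? When there is no such orbit, what is the obstruction?}
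\medskip

For surfaces, the question of the obstructions to generic transitivity is raised in \cite[Question~1.2]{Ko}, and a great deal is known. Mather's theorem \cite{Ma91} gives orbits which visit prescribed Aubry--Mather sets in a Birkhoff zone of a twist map. Generic area-preserving maps are studied by means of prime ends and homoclinic classes in \cite{Ma81,FL,LS}, and a $C^\infty$ closing lemma for Hamiltonian maps is proved in \cite{AI}. All these methods are two-dimensional. For $d\ge3$ and $r\ge2$, we know of no published global connecting lemma which applies to an arbitrary volume-preserving diffeomorphism.

\pg We show that the problem always reduces to pairs of sets.

\begin{Def}
An orbit \emph{visits} a set when it has a point in that set. Two open sets are \emph{joined} by $f$ when some orbit of $f$ visits both of them.
\end{Def}

Our main result is the following.

\begin{thm}\label{thm:main}
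Let $1\le r\le\infty$ and $f\in\Diff^r_\mu(M)$. Let $B_1,\dots,B_m$ be nonempty connected open subsets of $M$, any two of which are joined by $f$. Then every neighborhood of $f$ in $\Diff^r_\mu(M)$ contains a diffeomorphism with an orbit which visits all the sets $B_1,\dots,B_m$.
\end{thm}

The direction of time and the order of the visits do not matter. Indeed, the points whose orbits visit all the $B_j$ form an open set. By Poincar\'e recurrence, the forward orbit of almost every such point visits each $B_j$ infinitely often.

\pg To state the consequences for generic maps we need one more definition.

\begin{Def}
A nonempty compact set $K$ is \emph{weakly transitive} for $f$ when any two open sets which meet $K$ are joined by $f$. A \emph{barrier} is an invariant weakly transitive set $K$ such that $M\setminus K$ is the disjoint union of two nonempty invariant open sets. It \emph{separates} $U$ from $V$ when these two open sets can be chosen to contain $U$ and $V$ respectively.
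\end{Def}

The connecting orbits are not required to stay near $K$. A barrier disconnects $M$, so it has dimension at least $d-1$. The basic example is a KAM torus which bounds an invariant domain.

A \emph{first integral} of $f$ is a continuous function $F:M\to\R$ with $F\circ f=F$. We denote by $T_f$ the quotient of $M$ obtained by identifying the points at which all first integrals agree. Recall that a \emph{dendrite} is a compact, connected, locally connected metrizable space which contains no simple closed curve. It may be a single point.

\begin{thm}\label{thm:generic}
Let $1\le r\le\infty$. There is a residual subset $\mathscr R$ of $\Diff^r_\mu(M)$ such that every $f\in\mathscr R$ has the following properties.
\begin{itemize}
\item[(i)] Given nonempty connected open sets $B_1,\dots,B_m$, either one orbit visits all of them, or a barrier separates two of them. In particular, $f$ is transitive if and only if it has no barrier.
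\item[(ii)] Given a weakly transitive set $K$ and $\eps>0$, there is a finite orbit segment whose $\eps$-neighborhood contains $K$. Every maximal weakly transitive set is a Hausdorff limit of finite orbit segments.
\item[(iii)] Given a nonempty connected open set $\Omega$, there is a maximal weakly transitive set $K$ such that every component of $\Omega\setminus K$ has volume at most $\mu(\Omega)/2$.
\item[(iv)] The space $T_f$ is a dendrite.
\end{itemize}
\end{thm}

The two cases in (i) exclude each other, so (i) answers the problem above. Both theorems also hold for divergence-free vector fields (Theorem~\ref{thm:flows}).

\pg The proof of Theorem~\ref{thm:main} has two parts, which we describe for $m=3$. Let $\Gamma_i$ be an orbit which visits the two sets $B_j$ with $j\ne i$.

In the first part we leave the conservative class. We put a weak source of volume on $\Gamma_1$ and a sink of the same strength on $\Gamma_2$. A volume balance forces some orbit of the new map to meet both, and this orbit visits the three sets. We know almost nothing else about it. However, a shortest segment of it which visits the three sets avoids two of them, except at its endpoints.

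In the second part we restore the volume, using these two sets as room for the correction. They are far from the source and the sink, and the segment may be very dense in between. We therefore use the dynamics to carry the volume defect into the two sets, along finite pieces of the $\Gamma_i$. There Moser's lemma cancels it. The result preserves a density close to $\mu$, and a conjugacy close to the identity turns this density into $\mu$.

All supports are fixed before the strength of the source tends to $0$. This is why the argument works in every $C^r$ topology.

Two recent works use related devices. Du \cite{Du} finds orbits of a non-exact twist map and removes the non-exact force in a region which these orbits avoid. His perturbations are potentials which are small in $C^{1,\alpha}$. Crovisier and Potrie \cite{CP} perturb a partially hyperbolic map in a region with connected complement, and restore the volume outside it by Moser's method. The new points here are the use of shortest segments to find avoided sets of fixed size, and the transport of the defect along orbits.

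\pg We now comment on the scope of the results.

\smallskip
\noindent{\bf 6.1.} Suppose that an open subset of $M$ carries angle-action coordinates $(\theta,I)\in\T^k\times D$, with $D\subset\R^\ell$ and $\ell\ge2$. Take a triangle in $D$, and let $B_j$ be the product of $\T^k$ with a thin neighborhood of its $j$-th side. These three sets intersect pairwise. So, for an open and dense subset of the whole of $\Diff^r_\mu(M)$, the actions along some orbit come close to all three sides. For $\ell=1$, KAM tori can keep the action almost constant along all orbits.

\smallskip
\noindent{\bf 6.2.} First integrals of generic smooth incompressible flows are discussed in \cite{EPT}. In dimension three, Cardona \cite{Ca} proved that generically there is no nonconstant smooth one. Continuous first integrals cannot be excluded. Given a Cantor family of nested invariant domains with disjoint boundaries, one obtains such an integral by averaging their indicator functions against a non-atomic measure. Thus $T_f$ has dimension at least one on the open sets provided by KAM theory. Property (iv) shows that generically it never has larger dimension.

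\smallskip
\noindent{\bf 6.3.} Connectedness is necessary in Theorem~\ref{thm:main}. To see this, take three balls separated from each other by persistent tori, and let the $B_j$ be the unions of two of them. One must also allow the flux to change. For instance, consider $(x,y)\mapsto(x+y,y)$ on $\T^2$, with three slightly overlapping horizontal strips which cover $\T^2$. By Moser's twist theorem, no $C^\infty$-small Hamiltonian perturbation has an orbit visiting the three strips.

\smallskip
\noindent{\bf 6.4.} We do not prove a smooth closing lemma, nor a smooth version of Hayashi's lemma. In contrast with \cite{Cr}, we do not control where the orbit goes between its visits, except in the case of the maximal sets in (ii). We do not claim that these sets are closures of single orbits. For $d\ge4$, our perturbations of a symplectic map need not be symplectic.

\pg Section~\ref{sec:setting} introduces the notation and the auxiliary non-conservative maps. Their orbits are studied in Section~\ref{sec:orbits}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:restore}, and Theorem~\ref{thm:generic} in Section~\ref{sec:generic}. Section~\ref{sec:flows} deals with flows. Appendix~\ref{app:moser} proves the version of Moser's lemma that we use.

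\section{The setting: densities, sites and leaks}\label{sec:setting}

\pg We fix $r$ and a Riemannian distance on $M$. We use the standard facts that $\Diff^r(M)$ is a topological group, and that $(a,u)\mapsto a\circ u$ is continuous from $C^r(M)\times\Diff^r(M)$ to $C^r(M)$.

The \emph{saturation} of a set $E$ under a diffeomorphism $u$ is
\[
O_u(E)=\bigcup_{n\in\Z}u^n(E).
\]
Some orbit of $u$ visits $E_1,\dots,E_m$ if and only if $\bigcap_jO_u(E_j)\ne\emptyset$. When the $E_j$ are open, this is an open condition on $u$.

We fix a countable base of the topology of $M$ formed by connected open sets. Let $\mathscr B$ be the countable family of those finite unions of its elements which are nonempty and connected. Connected open subsets of $M$ are path connected, which gives the following property.

\smallskip
\noindent(E) \emph{If $C$ is a compact subset of a nonempty connected open set $W$, there is $G\in\mathscr B$ with $C\subset G$ and $\ov G\subset W$.}

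\pg Integrals, Jacobians and divergences are taken with respect to $\mu$. For $u\in\Diff^1(M)$, with Jacobian $J_u>0$, and for a continuous function $a$, we set
\[
L_ua=(a/J_u)\circ u^{-1}.
\]
This is the density of the image of the measure $a\mu$ under $u$. Hence $L_{u\circ v}=L_uL_v$, and
\begin{equation}\label{eq:transfer}
\int L_ua=\int a,\qquad \supp L_ua=u(\supp a),\qquad L_ua=(a\circ u^{-1})\,L_u1.
\end{equation}
The map $u$ preserves $a\mu$ if and only if $L_ua=a$.

The next two lemmas are forms of Moser's theorem \cite{Mo}. We prove them in Appendix~\ref{app:moser}, because we need to control both the supports and the regularity. In both of them, $W$ is a connected open set and $C\subset W$ is compact. The case $C=W=M$ is allowed.

\begin{lemma}\label{lem:div}
There are a compact set $C'\subset W$ and a linear map $R$ with the following properties. To each $C^1$ function $\eta$ with support in $C$ and integral $0$, it associates a vector field $R\eta$ with support in $C'$ such that $\dv R\eta=\eta$. If $\eta$ is $C^k$, $1\le k<\infty$, then $R\eta$ is $C^k$ and $\|R\eta\|_{C^k}\le c_k\|\eta\|_{C^k}$.
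\end{lemma}

\begin{lemma}\label{lem:moser}
Let $a_t,b_t$ be $C^r$ functions which tend to $1$ in $C^r$ as $t\to0$. Assume that $a_t-b_t$ has support in $C$ and integral $0$. Then for small $t$ there is $h_t\in\Diff^r(M)$, equal to the identity outside $W$, such that $L_{h_t}a_t=b_t$. Moreover $h_t\to\id$ in $C^r$ as $t\to0$.
\end{lemma}

\pg We now introduce the auxiliary maps. Fix $f\in\Diff^r_\mu(M)$.

\begin{Def}
A \emph{site} is a $C^\infty$ function $\beta\ge0$ on $M$ with $\int\beta=1$. A site $\beta$ \emph{reaches} an open set $G$ when $f^n(\supp\beta)\subset G$ for some $n\in\Z$.

Given two sites $\beta,\beta'$, a \emph{leak} from $\beta$ to $\beta'$ is a family $u_t\in\Diff^r(M)$, defined for small $t>0$, such that $u_t\to f$ in $C^r$ as $t\to0$ and
\begin{equation}\label{eq:leak}
L_{u_t}1=1+t(\beta'-\beta).
\end{equation}
\end{Def}

Leaks always exist. Indeed, Lemma~\ref{lem:moser} with $W=M$ gives diffeomorphisms $\varphi_t\to\id$ with $L_{\varphi_t}1=1+t(\beta'-\beta)$. Since $L_f1=1$, we may take $u_t=\varphi_t\circ f$.

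\section{Orbits of a leak}\label{sec:orbits}

The first lemma is the only place where a new connection is created.

\begin{lemma}\label{lem:balance}
Let $(u_t)$ be a leak from $\beta$ to $\beta'$. For each $t$, some orbit of $u_t$ visits both $\supp\beta$ and $\supp\beta'$.
\end{lemma}

\begin{proof}
The set $Q=O_{u_t}(\supp\beta)$ is Borel and satisfies $u_t^{-1}(Q)=Q$. By \eqref{eq:leak},
\[
\mu(Q)=\mu\big(u_t^{-1}(Q)\big)=\int_QL_{u_t}1=\mu(Q)+t\Big(\int_Q\beta'-1\Big).
\]
Hence $\int_Q\beta'=1$, and $Q$ meets $\supp\beta'$.
\end{proof}

The second lemma provides the room in which we will correct the volume.

\begin{lemma}\label{lem:short}
Let $u$ be a bijection of $M$. Let $G_1,\dots,G_m$ be sets with $\bigcap_jG_j=\emptyset$, all visited by one orbit of $u$. Then there are an orbit segment $x_0,\dots,x_N$ of $u$ which visits all the $G_j$, and two distinct indices $a,b$, such that
\[
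x_n\notin G_a\cup G_b\qquad\text{for }0<n<N.
\]
\end{lemma}

\begin{proof}
Among the segments which visit all the $G_j$, choose one with $N$ minimal. Then $N\ge1$, since the $G_j$ have no common point. By minimality, the segment $x_1,\dots,x_N$ misses some $G_a$, and the segment $x_0,\dots,x_{N-1}$ misses some $G_b$. If $a=b$, the whole segment would miss $G_a$. So $a\ne b$.
\end{proof}

\section{Restoring the volume and proof of Theorem~\ref{thm:main}}\label{sec:restore}

\subsection{Restoring the volume along a chain}

\begin{Def}
A \emph{chain} from the site $\beta$ to the site $\beta'$ is a finite sequence
\[
(\gamma_0,W_1,\gamma_1,\dots,W_k,\gamma_k),\qquad \gamma_0=\beta,\quad\gamma_k=\beta',
\]
where the $\gamma_l$ are sites and each $W_l$ is a connected open set reached by both $\gamma_{l-1}$ and $\gamma_l$.
\end{Def}

The sets $W_l$ may overlap, and their union need not be connected.

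\begin{prop}\label{prop:restore}
Consider a leak $(u_t)$ and a chain $(\gamma_0,W_1,\dots,W_k,\gamma_k)$, both from $\beta$ to $\beta'$. Then for small $t$ there are $\psi_t,h_t\in\Diff^r(M)$, tending to the identity in $C^r$ as $t\to0$, such that:
\begin{itemize}
\item $\psi_t$ is the identity outside $W_1\cup\dots\cup W_k$;
\item the map $g_t=h_t\circ\psi_t\circ u_t\circ h_t^{-1}$ preserves $\mu$.
\end{itemize}
In particular $g_t\to f$ in $\Diff^r_\mu(M)$.
\end{prop}

\begin{proof}
We write $L=L_{u_t}$, and we omit $t$ from the notation for the functions built below.

\pg We first check that no derivative is lost. The function $w=1+t(\beta'-\beta)$ is $C^\infty$. By \eqref{eq:transfer} and \eqref{eq:leak},
\[
La=w\cdot(a\circ u_t^{-1}),\qquad L^{-1}a=(a/w)\circ u_t.
\]
Therefore, for a fixed site $\gamma$ and a fixed $n\in\Z$, the function $L^n\gamma$ is $C^r$, and
\begin{equation}\label{eq:conv}
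L^n\gamma\longrightarrow\gamma\circ f^{-n}\quad\text{in }C^r\text{ as }t\to0.
\end{equation}

\pg For $1\le l\le k$, fix integers $p_l,q_l$ such that $f^{p_l}(\supp\gamma_{l-1})$ and $f^{q_l}(\supp\gamma_l)$ are contained in $W_l$. Let $C_l\subset W_l$ be a compact neighborhood of these two sets. Put
\[
\eta_l=L^{q_l}\gamma_l-L^{p_l}\gamma_{l-1}.
\]
By \eqref{eq:transfer}, $\eta_l$ has integral $0$, and its support lies in $C_l$ for small $t$.

For $n\in\Z$, define
\[
S_n=\sum_{i=0}^{n-1}L^i\quad\text{if }n\ge0,\qquad S_n=-\sum_{i=n}^{-1}L^i\quad\text{if }n<0,
\]
so that $(L-\mathrm I)S_n=L^n-\mathrm I$. Set
\[
\sigma=\sum_{l=1}^k\big(S_{q_l}\gamma_l-S_{p_l}\gamma_{l-1}\big),\qquad\rho=1+t\sigma.
\]
Then
\[
L\sigma-\sigma=\sum_{l=1}^k(\eta_l-\gamma_l+\gamma_{l-1})=\sum_{l=1}^k\eta_l-(\beta'-\beta).
\]
Together with \eqref{eq:leak}, this gives
\begin{equation}\label{eq:defect}
L\rho=\rho+t(\eta_1+\dots+\eta_k).
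\end{equation}
Thus the defect of $u_t$ relative to the measure $\rho\mu$ is a sum of terms of integral $0$, one in each $W_l$.

\pg For $0\le l\le k$, put $\rho_l=\rho+t\sum_{i>l}\eta_i$. Then $\rho_k=\rho$, and $\rho_0=L\rho$ by \eqref{eq:defect}. By \eqref{eq:conv}, each $\rho_l$ tends to $1$ in $C^r$. Moreover $\rho_{l-1}-\rho_l=t\eta_l$.

Lemma~\ref{lem:moser}, applied in $W_l$, gives diffeomorphisms $\psi_{t,l}\to\id$, equal to the identity outside $W_l$, with $L_{\psi_{t,l}}\rho_{l-1}=\rho_l$. Let $\psi_t=\psi_{t,k}\circ\dots\circ\psi_{t,1}$. This map fixes every point outside $W_1\cup\dots\cup W_k$, and
\[
L_{\psi_t\circ u_t}\,\rho=L_{\psi_t}\rho_0=\rho.
\]

Finally, $\bar\rho=\rho/\!\int\rho$ tends to $1$ in $C^r$ and has integral $1$. Lemma~\ref{lem:moser}, applied in $M$, gives $h_t\to\id$ with $L_{h_t}\bar\rho=1$. Hence
\[
L_{g_t}1=L_{h_t}L_{\psi_t\circ u_t}\,\bar\rho=L_{h_t}\bar\rho=1.\qedhere
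\]
\end{proof}

\subsection{The inductive step}
\setcounter{pg}{0}

\begin{prop}\label{prop:step}
Let $m\ge3$, and let $B_1,\dots,B_m$ be connected open sets. Assume that $f\in\Diff^r_\mu(M)$ has orbits $\Gamma_1,\Gamma_2,\Gamma_3$ such that:
\begin{itemize}
\item $\Gamma_1$ visits $B_j$ for all $j\ne1$;
\item $\Gamma_2$ visits $B_j$ for all $j\ne2$;
\item $\Gamma_3$ visits $B_1$ and $B_2$.
\end{itemize}
Then $f$ is a limit in $\Diff^r_\mu(M)$ of maps having an orbit which visits all the $B_j$.
\end{prop}

\begin{proof}
Let $P$ be the set of pairs $(i,j)$ for which the hypothesis states that $\Gamma_i$ visits $B_j$.

\pg Choose $z_i\in\Gamma_i$, and integers $n_{ij}$ with $f^{n_{ij}}(z_i)\in B_j$ for $(i,j)\in P$. By (E), there are connected open sets $G_j$ with $\ov{G_j}\subset B_j$ and $f^{n_{ij}}(z_i)\in G_j$ for $(i,j)\in P$. Fix $\eps>0$ such that the $\eps$-neighborhood of each $G_j$ lies in $B_j$. We may assume that $\bigcap_jB_j=\emptyset$, since otherwise $f$ itself has the required orbit.

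Choose sites $\beta_1,\beta_2,\beta_3$, with $\beta_i$ supported so close to $z_i$ that
\begin{equation}\label{eq:reach}
f^{n_{ij}}(\supp\beta_i)\subset G_j\qquad\text{for }(i,j)\in P.
\end{equation}

\pg We claim that for any two distinct indices $a,b$, there is a chain from $\beta_1$ to $\beta_2$ whose open sets are among $G_a,G_b$. If $\{a,b\}$ contains an index $c\ge3$, take
\[
(\beta_1,G_c,\beta_2).
\]
Otherwise $\{a,b\}=\{1,2\}$, and we take
\[
(\beta_1,G_2,\beta_3,G_1,\beta_2).
\]
Both are chains by \eqref{eq:reach}. Only finitely many chains occur in this way.

\pg Let $(u_t)$ be a leak from $\beta_1$ to $\beta_2$. For small $t$, the inclusions \eqref{eq:reach} remain true with $u_t$ in place of $f$. By Lemma~\ref{lem:balance}, some orbit of $u_t$ visits $\supp\beta_1$ and $\supp\beta_2$. It therefore visits all the $G_j$.

Lemma~\ref{lem:short} gives a segment $x_0,\dots,x_N$ and indices $a\ne b$, all depending on $t$. Let $\psi_t,h_t,g_t$ be given by Proposition~\ref{prop:restore} for the chain attached to $\{a,b\}$. Since there are finitely many chains, we still have $\psi_t\to\id$, $h_t\to\id$ and $g_t\to f$.

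The map $\psi_t$ fixes $x_1,\dots,x_{N-1}$, because these points lie outside $G_a\cup G_b$. Setting $y=h_t(x_0)$, we get
\[
g_t^n(y)=h_t(x_n)\quad\text{for }0\le n<N,\qquad g_t^N(y)=h_t\big(\psi_t(x_N)\big).
\]
For small $t$, both $h_t$ and $\psi_t$ move every point by less than $\eps/2$. Then $\dist(g_t^n(y),x_n)<\eps$ for $0\le n\le N$, however large $N$ is. The segment $x_0,\dots,x_N$ visits all the $G_j$, so the orbit of $y$ under $g_t$ visits all the $B_j$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}}

There is nothing to prove if $m\le2$. For $2\le k\le m$, let $\mathscr V_k$ be the set of $g\in\Diff^r_\mu(M)$ such that each subfamily of $k$ of the sets $B_j$ is visited by an orbit of $g$. These sets are open and decrease with $k$. By assumption $f\in\mathscr V_2$.

Fix $k$ with $2\le k<m$, and a subfamily of $k+1$ sets. Every element of $\mathscr V_k$ satisfies the hypothesis of Proposition~\ref{prop:step} for this subfamily. So the elements of $\mathscr V_k$ having an orbit which visits the subfamily form an open and dense subset of $\mathscr V_k$. Intersecting over the finitely many subfamilies, we see that $\mathscr V_{k+1}$ is dense in $\mathscr V_k$. Hence $\mathscr V_m$ is dense in $\mathscr V_2$. \qed

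\section{Generic diffeomorphisms and proof of Theorem~\ref{thm:generic}}\label{sec:generic}

\subsection{The Helly property}

\begin{prop}\label{prop:helly}
There is a residual set $\mathscr R\subset\Diff^r_\mu(M)$ with the following property. Let $f\in\mathscr R$, and let $B_1,\dots,B_m$ be nonempty connected open sets whose saturations $O_f(B_j)$ intersect pairwise. Then $\bigcap_jO_f(B_j)\ne\emptyset$.
\end{prop}

\begin{proof}
Let $\mathbf G$ be a finite subfamily of $\mathscr B$. Denote by $\mathscr P(\mathbf G)$ the set of maps which join any two of its members, and by $\mathscr V(\mathbf G)$ the set of maps with an orbit visiting all of them. Both sets are open. By Theorem~\ref{thm:main}, $\mathscr V(\mathbf G)$ is dense in $\mathscr P(\mathbf G)$. So the set
\[
\mathscr V(\mathbf G)\cup\big(\Diff^r_\mu(M)\setminus\ov{\mathscr P(\mathbf G)}\big)
\]
is open and dense. Let $\mathscr R$ be the intersection of these countably many sets. It is dense, since $\Diff^r_\mu(M)$ is a Baire space.

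Let $f$ and the $B_j$ be as in the statement. For each pair of sets, choose an orbit which visits both, and mark one point of this orbit in each of the two. By (E), there is $G_j\in\mathscr B$, contained in $B_j$, which contains all the points marked in $B_j$. For $\mathbf G=\{G_1,\dots,G_m\}$ we have $f\in\mathscr P(\mathbf G)$. Hence $f\in\mathscr V(\mathbf G)$.
\end{proof}

In the rest of this section we fix $f\in\mathscr R$ and write $O=O_f$.

\subsection{Barriers: proof of (i)}

Assume that no orbit visits all the $B_j$. By Proposition~\ref{prop:helly}, two of them, say $U$ and $V$, are not joined. We take the frontier of a suitable part of the exterior of $O(U)$. This construction goes back to Birkhoff; see \cite{Moe,GM} for its use on the annulus.

Set $A=O(U)$. The open set $V$ is disjoint from $A$, hence from $\ov A$. Let $V_0$ be the component of $M\setminus\ov A$ which contains $V$. Put
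\[
W=O(V_0),\qquad K=\ov W\setminus W.
\]
The set $K$ is compact and invariant. Its complement is the disjoint union of the invariant open sets $W$ and $M\setminus\ov W$, which contain $V$ and $U$ respectively. In particular $K\ne\emptyset$, since $M$ is connected.

The set $W$ is a union of components of the open set $M\setminus\ov A$, so it is relatively closed in $M\setminus\ov A$. Therefore
\[
K\subset\ov A\cap\ov W.
\]

It remains to prove that $K$ is weakly transitive. It is enough to consider two connected open sets $B,B'$ which meet $K$. Each of them meets both $A$ and $W$. If $B$ meets $f^n(V_0)$, then $B\cup f^n(V_0)$ is connected, and its saturation is $W\cup O(B)$. The same applies to $B'$. So the three sets
\[
A,\qquad W\cup O(B),\qquad W\cup O(B')
\]
are saturations of connected open sets, and they intersect pairwise. By Proposition~\ref{prop:helly} they have a common point. This point is not in $W$, because $A\cap W=\emptyset$. So it lies in $O(B)\cap O(B')$, and $B,B'$ are joined. Thus $K$ is a barrier which separates $U$ from $V$.

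Finally, a barrier prevents transitivity. If there is none, then any two nonempty open sets are joined, and $f$ has a dense orbit by Baire's theorem. \qed

\subsection{Weakly transitive sets: proofs of (ii) and (iii)}

We start with two observations. First, a Hausdorff limit of finite orbit segments is weakly transitive. Indeed, two open sets which meet the limit are both visited by all but finitely many of the segments. Second, the closure of the union of a totally ordered family of weakly transitive sets is weakly transitive. By Zorn's lemma, each weakly transitive set is therefore contained in a maximal one.

\begin{proof}[Proof of \textup{(ii)}]
Cover $K$ by finitely many connected open sets of diameter less than $\eps$, each of which meets $K$. They are pairwise joined. By Proposition~\ref{prop:helly}, some finite orbit segment visits all of them, and its $\eps$-neighborhood contains $K$.

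As $\eps\to0$, a subsequence of these segments converges to a weakly transitive set which contains $K$. If $K$ is maximal, this limit is $K$.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Let $G_1,G_2,\dots$ enumerate, possibly with repetitions, the sets $G\in\mathscr B$ such that $\ov G\subset\Omega$ and $\mu(G)>\mu(\Omega)/2$. Such sets exist, by (E) and the inner regularity of $\mu$. Any two of them intersect.

By Proposition~\ref{prop:helly}, for each $n$ some finite orbit segment visits $G_1,\dots,G_n$. A subsequence of these segments converges to a weakly transitive set which meets every $\ov{G_j}$. Let $K$ be a maximal weakly transitive set containing this limit.

Suppose that a component of $\Omega\setminus K$ has volume greater than $\mu(\Omega)/2$. By (E) and inner regularity, it contains some $\ov{G_j}$. This is impossible, since $K$ meets $\ov{G_j}$.
\end{proof}

At a fixed precision, the conclusion holds on an open and dense set.

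\begin{cor}
Let $\eps>0$. For every map in an open and dense subset of $\Diff^r_\mu(M)$, there is a finite orbit segment such that all the components of the complement of its $\eps$-neighborhood have volume at most $1/2$.
\end{cor}

\begin{proof}
Let $f\in\mathscr R$, and let $K$ be given by (iii) for $\Omega=M$. By (ii), the open $\eps$-neighborhood of some orbit segment of $f$ contains the compact set $K$. This inclusion persists for the corresponding segment of every map close to $f$, with the same set $K$. So the property holds on a neighborhood of the dense set $\mathscr R$.
\end{proof}

\subsection{First integrals: proof of (iv)}

Choose a sequence $(F_n)$ which is uniformly dense in the space of first integrals. Let $\pi=(F_n):M\to\R^\N$. The fibers of $\pi$ are the classes which define $T_f$. As $M$ is compact, we may identify $T_f$ with $\pi(M)$. So $T_f$ is compact, connected and metrizable. It is locally connected, being a quotient of a locally connected space. The first integrals are exactly the functions $\bar F\circ\pi$ with $\bar F$ continuous on $T_f$.

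\begin{lemma}\label{lem:fibers}
If $N\subset T_f$ is nonempty, connected and open, then $\pi^{-1}(N)$ is the saturation of a connected open set.
\end{lemma}

\begin{proof}
Let $G$ be the saturation of one component of the invariant open set $\pi^{-1}(N)$, and let $G'=\pi^{-1}(N)\setminus G$. Both sets are invariant. Both are unions of components of $\pi^{-1}(N)$, so they are open.

Choose a continuous function $\chi\ge0$ on $T_f$ which is positive exactly on $N$. Set $F=(\chi\circ\pi)\,\mathbf 1_G$. This function is invariant, and it is continuous on $G\cup G'$. It is also continuous at all other points, because $0\le F\le\chi\circ\pi$ and $\chi\circ\pi$ vanishes there. So $F=\bar F\circ\pi$ with $\bar F$ continuous.

On $N$, the continuous function $\bar F/\chi$ takes only the values $0$ and $1$, and it takes the value $1$. Since $N$ is connected, it is identically $1$. Hence $G'=\emptyset$.
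\end{proof}

Suppose that $T_f$ contains a simple closed curve. Three points divide it into three compact arcs, which intersect pairwise and have no common point. For small $\delta>0$, the open $\delta$-neighborhoods of these arcs still have no common point. Let $N_j$ be the component of the $j$-th neighborhood which contains the $j$-th arc. It is open, by local connectedness.

The sets $\pi^{-1}(N_j)$ intersect pairwise and have no common point. By Lemma~\ref{lem:fibers}, this contradicts Proposition~\ref{prop:helly}. So $T_f$ is a dendrite, and the proof of Theorem~\ref{thm:generic} is complete. \qed

\medskip
In concrete terms, every simple closed curve in $M$ contains two distinct points at which all the first integrals of $f$ agree.

\section{An addendum for flows}\label{sec:flows}

All our definitions make sense for flows, with real times in place of integers and compact orbit arcs in place of finite segments.

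\begin{thm}\label{thm:flows}
Theorems~\ref{thm:main} and~\ref{thm:generic} hold in the space of divergence-free $C^r$ vector fields on $M$, for $1\le r\le\infty$.
\end{thm}

\begin{proof}
The deduction of the two theorems from Proposition~\ref{prop:step} is unchanged. So we only have to prove that proposition for a divergence-free field $X$. We keep paragraphs 1 and 2 of its proof, which provide the sets $G_j$, the sites $\beta_i$ and the chains. In particular $\bigcap_j\ov{G_j}=\emptyset$.

\pg By Lemma~\ref{lem:div}, there is a $C^\infty$ field $Y$ with $\dv Y=\beta_1-\beta_2$. Let $\Phi^s$ be the flow of $X_t=X+tY$, for small $t>0$. The Jacobian of $\Phi^s$ is
\begin{equation}\label{eq:jac}
J_s=\exp\Big(t\int_0^s(\beta_1-\beta_2)\circ\Phi^\tau\,d\tau\Big).
\end{equation}
The saturation $Q$ of $\supp\beta_1$ under this flow is $\sigma$-compact and invariant. So $\int_QJ_s=\mu(Q)$ for all $s$. Differentiating at $s=0$ gives $\int_Q\beta_2=\int_Q\beta_1=1$. As before, for small $t$ some compact orbit arc of $X_t$ visits all the $G_j$.

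\pg Among its subarcs which meet all the closed sets $\ov{G_j}$, there is by compactness one of minimal duration. Write it as $x:[0,T]\to M$. We have $T>0$.

For each $\delta\in(0,T)$, the arc $x([\delta,T])$ misses some $\ov{G_j}$. There are finitely many indices, so $x((0,T])$ misses some $\ov{G_a}$. Similarly $x([0,T))$ misses some $\ov{G_b}$, and $a\ne b$. By continuity, the whole arc $x([0,T])$ misses the open set $G_a\cup G_b$.

\pg Let $(\gamma_0,W_1,\dots,W_k,\gamma_k)$ be the chain attached to $\{a,b\}$. Write $L^s=L_{\Phi^s}$. By \eqref{eq:jac}, for a site $\gamma$ the function $L^s\gamma=(\gamma/J_s)\circ\Phi^{-s}$ is $C^r$ jointly in $s$ and in the point of $M$. Each of its derivatives of order at most $r$ is bounded uniformly for bounded $s$ and small $t$. It satisfies the continuity equation
\[
\partial_sL^s\gamma=-\dv\big((L^s\gamma)X_t\big).
\]
So, with $S_p\gamma=\int_0^pL^s\gamma\,ds$, we have
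\[
\dv\big((S_p\gamma)X_t\big)=\gamma-L^p\gamma.
\]

Define $\eta_l$ and $\sigma$ by the same formulas as in the proof of Proposition~\ref{prop:restore}, now with real times $p_l,q_l$. Then $\dv(\sigma X_t)=\beta_2-\beta_1-\sum_l\eta_l$. Since $\dv X_t=t(\beta_1-\beta_2)$, we get
\[
\dv\big((1+t\sigma)X_t\big)=-t\sum_l\eta_l.
\]
Lemma~\ref{lem:div} gives fields $Z_l$ supported in $W_l$, with $\dv Z_l=\eta_l$, which remain bounded in $C^r$ as $t\to0$. The field
\[
\widetilde X_t=(1+t\sigma)X_t+t\sum_lZ_l
\]
is divergence-free and tends to $X$ in $C^r$.

The $Z_l$ vanish along $x([0,T])$. So, for small $t$, the field $\widetilde X_t$ is a positive multiple of $X_t$ along this arc. Up to a change of time, the arc is therefore an orbit arc of $\widetilde X_t$. It meets every $\ov{G_j}$, hence every $B_j$.
\end{proof}

\appendix

\section{A reminder on Moser's lemma}\label{app:moser}

The arguments below are classical and go back to \cite{Mo}.

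\begin{proof}[Proof of Lemma~\ref{lem:div}]
Assume first that $W$ is a coordinate cube $(0,1)^d$, in which $d\mu=\kappa(x)\,dx$. Fix a smooth function $\xi$ with compact support in $(0,1)$ and integral $1$. Set $e_0=\kappa\eta$, and for $1\le i\le d$,
\[
e_i(x)=\xi(x_1)\cdots\xi(x_i)\int_{(0,1)^i}e_0(s_1,\dots,s_i,x_{i+1},\dots,x_d)\,ds.
\]
Then $e_d=0$, and $e_{i-1}-e_i$ has integral $0$ in the variable $x_i$. So the function
\[
Z_i(x)=\int_0^{x_i}(e_{i-1}-e_i)(x_1,\dots,x_{i-1},s,x_{i+1},\dots,x_d)\,ds
\]
has support in a compact subset of the cube which depends only on $C$ and $\xi$. Moreover $\sum_i\partial_iZ_i=e_0$. The field $R\eta=\kappa^{-1}(Z_1,\dots,Z_d)$ has all the required properties.

In general, cover $C$ by coordinate cubes $Q_1,\dots,Q_p\subset W$ whose union is connected. Choose smooth functions $\chi_i$ with compact support in $Q_i$ such that $\sum_i\chi_i=1$ on $C$. Choose also sites $\theta_i$ supported in $Q_i$. The numbers $\lambda_i=\int\chi_i\eta$ have sum $0$, so
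\[
\eta=\sum_i(\chi_i\eta-\lambda_i\theta_i)+\sum_i\lambda_i(\theta_i-\theta_1).
\]
By inserting sites supported in the overlaps of the cubes, we write each $\theta_i-\theta_1$ as a fixed finite sum of smooth functions of integral $0$, each supported in one cube. We then apply the first case to every term.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moser}]
Let $Y=R(a_t-b_t)$, and let $\rho_s=(1-s)a_t+sb_t$ for $0\le s\le1$. For small $t$, the functions $\rho_s$ are positive. The time-dependent field $Y/\rho_s$ is of class $C^r$ and has support in $C'$. It generates an isotopy $(k_s)$ of $C^r$ diffeomorphisms, with $k_0=\id$, which is the identity outside $C'$. By Liouville's formula,
\[
\frac{d}{ds}\Big[(\rho_s\circ k_s)\,J_{k_s}\Big]=\Big[(\partial_s\rho_s+\dv Y)\circ k_s\Big]J_{k_s}=0.
\]
So $h_t=k_1$ satisfies $(b_t\circ h_t)J_{h_t}=a_t$, that is, $L_{h_t}a_t=b_t$. As $t\to0$, the field $Y/\rho_s$ tends to $0$ in $C^r$, uniformly in $s$. Hence $h_t\to\id$ in $C^r$.
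\end{proof}

\end{document}
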